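# The Weil representation of a p-adic dual pair is a Slodowy correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Weil representation of a p-adic dual pair, completed at any pair of cuspidal supports, as a module over the two Hecke algebras. It is the equivariant homology of an explicit correspondence, a graded Slodowy slice, between two Vogan varieties. This holds for all general linear, symplectic–orthogonal, metaplectic–orthogonal and unitary pairs. We deduce a formula for the composition factors of the big and higher theta lifts of every irreducible representation. After a partial Fourier transform, the Howe correspondence becomes direct sum with one fixed quiver representation. The small theta lift occurs exactly once in the big one. For general linear pairs we also find the exact projective dimension of the Weil representation.

## 1. Introduction

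Let $F$ be a finite extension of $\mathbb Q_p$, for any $p$. Let $(G,G')$ be one of the following dual pairs, with Weil representation $\omega$.

* **Case A** (type II): $(\mathrm{GL}_n(D),\mathrm{GL}_m(D))$, for a central division algebra $D$ over $F$.
* **Case B** (type I): a symplectic–orthogonal, metaplectic–orthogonal or unitary pair, on spaces of dimensions $n,m$.

For an irreducible representation $\pi$ of $G$, put $\Theta_r(\pi)=H_r(G,\omega\otimes\pi^\vee)$. This is the smooth dual of $\mathrm{Ext}^r_G(\omega,\pi)_{\rm sm}$. The big theta lift is $\Theta(\pi)=\Theta_0(\pi)$, and its cosocle $\theta(\pi)$ is the small theta lift.

### 1.1. Previous results

Howe duality says that $\theta(\pi)$ is irreducible or zero. In case A, Mínguez [Mi] proved this and computed $\theta(\pi)$. In case B, duality is due to Howe, Waldspurger and Gan–Takeda [GT], and $\theta(\pi)$ was computed by Atobe–Gan [AG] and Bakić–Hanzer [BH].

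These results describe the irreducible quotients of $\omega$. Much less is known about $\omega$ itself, or about the lifts $\Theta_r$ introduced by Adams–Prasad–Savin [APS].

In case A, the lifts are known when a Godement–Jacquet $L$-function is regular at a critical point, and for characters [FSX, CLLTZ]. Wu [Wu] computed big lifts of Speh representations. Droschl [Dr] computed all lifts of ladder representations and, in equal rank, of balanced multisegments. The paper [CLLTZ] proves that $\omega$ is projective over $G$ exactly when $m\ge 2n-1$. It asks for the projective dimension in general, and for the Hecke module structure of $\omega$.

In case B, the structural results concern discrete series and tempered representations [Mu, MC], or prove irreducibility under additional hypotheses [CZ].

The equality $[\Theta(\pi):\theta(\pi)]=1$ is known in case A [Wu] and over archimedean fields [GW].

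### 1.2. Notation

**Cuspidal supports.** In case A, let $\nu=|\mathrm{Nrd}|^{\deg D}$, and twist the unitary Weil representation by $(\nu\boxtimes\nu^{-1})^{(m-n)/2}$. Put $a=\frac12$ and $I=a+\mathbb Z$. Call the characters $\nu^c$ of $D^\times$, with $c\in I$, *distinguished*.

In case B, put $\alpha=m-n-\epsilon$, where $\epsilon=1,-1,0$ according as the space of $G'$ is orthogonal, symplectic or (skew-)hermitian. Put $I=\frac{\alpha+1}2+\mathbb Z$. The distinguished characters for $G$ are $\xi|\cdot|^c$ with $c\in I$, where $\xi$ is the splitting character in Kudla's filtration. Those for $G'$ are defined likewise, with $\xi'$.

Write a cuspidal support for $G$ as $(\tau,\lambda,\sigma)$, where:

* $\sigma$ is a cuspidal representation of a group $G_0$ in the Witt tower (the trivial group in case A);
* $\lambda$ lists the exponents of the $N$ distinguished factors, up to order, and up to sign in case B;
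* $\tau$ consists of the remaining factors.

Use primes for $G'$. In case B, put $a=(\alpha_0+1)/2$, where $\alpha_0$ is the value of $\alpha$ for $(G_0,G_0')$. In both cases put
$$b=a-1+N'-N .$$

By Kudla's filtration, $\omega$ can pair two supports only if $\sigma\boxtimes\sigma'$ occurs in the Weil representation of $(G_0,G'_0)$ and $\tau'$ is the usual transfer of $\tau$. We call such supports *matched*.

The block completed at $(\tau,\lambda,\sigma)$ is the module category of $H^\circ\hat\otimes H_\lambda$. Here $H_\lambda$ is a completed graded Hecke algebra of type A or B, and $H^\circ$ accounts for $\tau$; see §3.

**The dual side.** A *string* $J$ is a graded space with basis $w_u,w_{u+1},\dots,w_t$, where $\deg w_j=j$, and with the operator $w_j\mapsto w_{j-1}$, $w_u\mapsto 0$. We allow $t=u-1$, so that $J=0$.

In case A, let $V$ and $W$ be graded complex vector spaces with degrees $\lambda$ and $-\lambda'$.

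In case B, all graded spaces carry a nondegenerate form pairing degree $c$ with degree $-c$. The form is symmetric if $I=\mathbb Z$ and alternating otherwise. Let $V^0$ be the sum of the strings centred at $0$ of positive lengths $2k-1,2k-3,\dots$, where $k=|a-1|$. Form $V$ by adding a hyperbolic plane with degrees $\pm c$ for each entry $c$ of $\lambda$. Define $W^0$ and $W$ in the same way from $k'=|a|$ and $\lambda'$.

Let $\mathfrak X_V$ be the stack of endomorphisms of $V$ of degree $-1$, modulo graded automorphisms. In case B, take skew-adjoint endomorphisms modulo all graded isometries. Lusztig's semisimple complex $L_\lambda$ on $\mathfrak X_V$ has completed Ext algebra $H_\lambda$; see §4.

An irreducible $\pi$ therefore corresponds to a pair $(\pi^\circ,\mathcal I_\pi)$. Here $\pi^\circ$ is a simple $H^\circ$-module, and $\mathcal I_\pi$ is an intersection complex occurring in $L_\lambda$. We normalize $\mathcal I_\pi$ to be pure of weight $0$.

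**The slice.** Let $U$ be a graded space, $J$ a string, and $\widehat U=U\oplus J$. Consider triples $(x,y,\eta)$, where $x$ is an endomorphism of $U$ as above, $y\in U_{u-1}$ and $\eta\in U_{t+1}^*$. In case B, we require $u=-t$ and $\eta=\langle\cdot,y\rangle$, and we normalize $\langle w_t,w_{-t}\rangle=-1$ if $J\neq0$. Put $w_{u-1}=y$ and define
$$\hat x\,v=xv+\eta(v)w_t\quad(v\in U),\qquad \hat x\,w_j=w_{j-1}\quad(u\le j\le t).\tag{1}$$
For $J=0$ this reads $\hat x=x+y\otimes\eta$. Let $\mathcal S(U,J)$ be the stack of such triples modulo automorphisms of $U$. It maps to $\mathfrak X_U$ by $x$ and to $\mathfrak X_{\widehat U}$ by $\hat x$.

Define the correspondence $\mathfrak X_V\xleftarrow{\,p\,}\mathcal Y\xrightarrow{\,q\,}\mathfrak X_W$ to be $\mathcal S(U,J)$ with the following data.

| | $U$ | $\widehat U$ | $[u,t]$ in case A | $[u,t]$ in case B |
|---|---|---|---|---|
| $b\ge-\frac12$ | $V$ | $W$ | $[\frac12,b]$ | $[-b,b]$ |
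| $b\le-\frac12$ | $W$ | $V$ | $[b+1,-\frac12]$ | $[b+1,-b-1]$ |

Put $\mathcal Y=\emptyset$ if $\widehat U\not\cong U\oplus J$. For $b=-\frac12$ the two rows agree after rescaling $y$.

### 1.3. Results

Write $\mathbb D$ for Verdier duality.

**Theorem A.** *At any matched pair of cuspidal supports, the completion of $\omega$ is isomorphic to*
$$H^\circ\ \hat\boxtimes\ H^*\big(\mathcal Y,\ \mathbb D(p^*L_\lambda\otimes q^*L'_{\lambda'})\big)^\wedge ,$$
*for a suitable normalization of the equivalences with Hecke modules. When this is nonzero, $H'^\circ\cong (H^\circ)^{\rm op}$ and the first factor is the regular bimodule.*

The regular bimodule gives a bijection $\pi^\circ\leftrightarrow\pi'^\circ$. Call $\pi,\pi'$ *matched* if their supports are matched, $\mathcal Y\neq\emptyset$, and $\pi^\circ\leftrightarrow\pi'^\circ$. Otherwise $\pi'$ occurs in no $\Theta_r(\pi)$.

**Theorem B.** *For matched $\pi,\pi'$ and every $r\ge0$,*
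$$[\Theta_r(\pi):\pi']=\sum_j\big[\mathrm{gr}^W_{j-r}\,{}^p\mathcal H^j(p_!q^*\mathcal I_{\pi'}):\mathcal I_\pi\big].$$

On the right we count constituents of the underlying perverse sheaves, ignoring shifts. In particular, within each case, these multiplicities depend on the field, the groups and the cuspidal pair $(\sigma,\sigma')$ only through the number $a$.

Now apply the Fourier transform in the arrows $t+1\to t$ and $u\to u-1$, for both $U$ and $\widehat U$. This gives stacks $\mathfrak X^\sharp_U$ and $\mathfrak X^\sharp_{\widehat U}$ of representations of a type A quiver in which these arrows are reversed. The transform of $\mathcal I_\pi$ is the intersection complex of an orbit and a rank one local system on it. We call this pair the *$\sharp$-parameter* of $\pi$. Let
$$\iota:\mathfrak X^\sharp_U\to\mathfrak X^\sharp_{\widehat U},\qquad x\mapsto x\oplus J .$$

**Theorem C.** *Let $\pi,\pi'$ be matched. Let $(O,\mathcal L)$ and $(\widehat O,\widehat{\mathcal L})$ be their $\sharp$-parameters, on the sides of $U$ and $\widehat U$ respectively.*

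1. *If $J\ne0$, then $\pi\boxtimes\pi'$ is a quotient of $\omega$ if and only if $\widehat O=\iota(O)$ and $\mathcal L=\iota^*\widehat{\mathcal L}$.*
2. *If $J=0$, it is a quotient if and only if $\widehat O=O$ and $\mathcal L=\widehat{\mathcal L}\otimes\mathcal K|_O$ up to shift. Here $\mathcal K$ is the Gauss sum complex of §6.*
3. *For every irreducible $\pi$ with $\Theta(\pi)\neq0$, we have $[\Theta(\pi):\theta(\pi)]=1$.*

Part 3 is new in case B.

Write $c\sim j$ if $c=j$ in case A, and if $c=\pm j$ in case B. Let $m_j(\lambda)$ be the number of entries $c\sim j$ of $\lambda$, and put
$$d(j)=(j-b-1)_++(a-1-j)_+ .$$

**Theorem D.** *The part of $\Theta_r(\pi)$ at a matched support vanishes for $r>\min_{j\in I}\big(m_j(\lambda)+d(j)\big)$. In case A, for all $n,m$, the projective dimension of $\omega$ over $\mathrm{GL}_n(D)$ is exactly*
$$\max\{r\ge0:\ r(r+m-n+1)\le n\}.$$

We do not treat quaternionic type I pairs. Our parameters come from Hecke algebras, in the convention dual to Langlands' under the Aubert involution. We neither use nor prove a comparison with the endoscopic labelling.

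### 1.4. Method and credit

Kudla's filtrations for $G$ and $G'$ give two families of exact sequences. Mínguez uses both to control irreducible quotients. We show that together they determine the entire module (§2). We then check that the Weil representation (§3) and the slice (§4) satisfy the same sequences.

The shape of $\mathcal Y$ is suggested by Adams' conjecture and by relative Langlands duality [BZSV, GaW]. For related unramified categorical statements see [Fu, Me]. A K-theoretic description at Iwahori level in case A was conjectured in [FH]. Over finite fields, theta bimodules were related to Springer theory in [MQYZ].

## 2. A rigidity theorem

### 2.1. Graded Hecke algebras

Let $\mathfrak S_N$ be the permutation group in case A, and the signed permutation group in case B. For a simple transposition $s=s_l$, put $\beta_s=x_l-x_{l+1}$ and $\kappa_s=1$. For the sign change $s=s_N$, put $\beta_s=x_N$ and $\kappa_s=k$, where $k\ge 0$ is a parameter.

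The graded Hecke algebra is generated by $\mathbb C[\mathfrak S_N]$ and $\mathbb C[x_1,\dots,x_N]$, with
$$sf-s(f)s=\kappa_s\,(f-s(f))/\beta_s .$$
It has an anti-involution fixing the generators, which we use to identify left and right modules.

For an orbit $\lambda\subset I^N$, let $H_\lambda$ be the completion at $\lambda$. Its centre $Z_\lambda$ is a regular local ring of dimension $N$. Its global dimension is at most $N$, because the graded Hecke algebra is a filtered deformation of $\mathbb C[x]\rtimes\mathfrak S_N$. It contains
$$A=\prod_{i\in\lambda}A_i,\qquad A_i=\mathbb C[[x-i]],$$
with idempotents $e(i)$. Let $K$ be the total fraction ring of $A$.

The elements $\varphi_s=\kappa_s-\beta_ss$ satisfy
$$\varphi_sf=s(f)\varphi_s,\qquad \varphi_s^2=\kappa_s^2-\beta_s^2 .$$
The elements $n_s=(\kappa_s-\beta_s)^{-1}\varphi_s$ satisfy the Coxeter relations. They identify $H_\lambda\otimes\mathrm{Frac}\,Z_\lambda$ with $K\rtimes\mathfrak S_N$ [L2].

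Put $\mathbf H_N=\bigoplus_\lambda H_\lambda$ and $\mathbf P=\bigoplus_{c\in I}\mathbb C[[z-c]]$. Tensor products are completed summand by summand. Let $\mathrm{Res}$ be restriction to $x_1$ and the copy of $\mathbf H_{N-1}$ on $x_2,\dots,x_N$. Put
$$\mathrm{Ind}\,M=\mathbf H_N\otimes_{\mathbf P\otimes\mathbf H_{N-1}}(\mathbf P\otimes M).$$
In case B, the embedding used here is $z=x_1$, with $\mathbf H_{N-1}$ on the last variables. In case A it is $z=-x_N$, with $\mathbf H_{N-1}$ on the first variables. The module $\mathrm{Ind}\,M$ has a commuting action of $z$. Primes refer to a second tower, with parameter $k'$.

### 2.2. Kudla systems

**Definition.** A *Kudla system* with parameter $a$ is a family of $\mathbf H_N\otimes\mathbf H'_{N'}$-modules $B_{N,N'}$, zero for negative indices, with $B_{0,0}=\mathbb C$ and exact sequences
$$0\to\mathrm{Ind}'B_{N-1,N'-1}\to\mathrm{Res}\,B_{N,N'}\to B_{N-1,N'}\to0\qquad(N\ge1),\tag{K}$$
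$$0\to\mathrm{Ind}\,B_{N-1,N'-1}\to\mathrm{Res}'B_{N,N'}\to B_{N,N'-1}\to0\qquad(N'\ge1).\tag{K$'$}$$
With $b=a-1+N'-N$, we require the following. In (K), $x_1$ acts by $z$ on the submodule and by $b+1$ on the quotient. In (K′), $x_1'$ acts by $z$ on the submodule and by $-b$ on the quotient.

Exchanging the two sides replaces $a$ by $1-a$. Write $B_\lambda$ for the $\lambda$-component of $B_{N,N'}$. We record two consequences of the definition.

**(a)** The module $B_{N,0}$ is one-dimensional, of weight $(b+1,\dots,a-1)$. The module $B_{0,N'}$ is one-dimensional, of weight $(-b,\dots,-a)$.

In case B, the relation $sx+xs=2k$ therefore forces $k=|a-1|$, and likewise $k'=|a|$. If $k=0$, then $s_N\mapsto-s_N$ is an automorphism of the tower. We use it to make $s_1$ act trivially on $B_{1,0}$. We do the same on the other side if $k'=0$, and call the resulting system *normalized*. In a normalized system, the weights determine all these one-dimensional modules.

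**(b)** Put $f=\prod_l(x_l-b-1)$ and iterate (K). If $N>N'$, then $f$ kills $B_\lambda$. If $N\le N'$, then $e(i)B_\lambda$ contains
$$\Pi_i=e(i)(\mathrm{Ind}')^NB_{0,N'-N},$$
and $f$ kills the quotient.

The module $\Pi_i$ is free over $A_i$. Over $\mathrm{Frac}\,A_i$, its generating weight has multiplicity one. Hence its $\mathbf H'$-linear endomorphisms over that field are scalars.

### 2.3. Depth and torsion

A *cell* is a $Z_\lambda$-module $\mathbb C[[t_1,\dots,t_h]]$ defined by a substitution
$$x=(c_1+t_1,\dots,c_h+t_h,\ c_{h+1},\dots,c_N),\qquad c\in\lambda .$$
Call $c_{h+1},\dots,c_N$ its *frozen entries*. A cell has depth $h$. Its annihilator is its only associated prime, and determines the frozen entries up to order and $\sim$.

**Lemma 2.1.** *Fix $j\in I$. Then $B_\lambda$ has a finite filtration by cells in which the frozen entries other than $j$ are distinct and lie in the union of open intervals $(b,j)\cup(j,a)$.*

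*Proof.* We induct on $N+N'$. If $N=0$ or $N'=0$, use (a). Otherwise use (K) when $j\ge b+1$, and (K′) when $j\le b$.

In either sequence the submodule is, over $Z_\lambda$, a finite sum of components of $\mathbf P\otimes B_{N-1,N'-1}$. This has the same $b$ and introduces no frozen entry.

The quotient in (K) replaces $b$ by $b+1$ and freezes one entry $b+1$. That entry either equals $j$ or lies in $(b,j)\setminus(b+1,j)$. The quotient in (K′) freezes nothing and replaces $b$ by $b-1$. In that case $(b-1,j)\cap I$ is empty. ∎

Thus $B_\lambda$ is finite over $Z_\lambda$, of depth at least $N-m_j(\lambda)-d(j)$. Dividing a module by a regular element of the maximal ideal of $Z_\lambda$ raises its projective dimension by one. Hence $\mathrm{pd}+\mathrm{depth}\le N$, and
$$\mathrm{pd}_{H_\lambda}B_\lambda\le m_j(\lambda)+d(j)\qquad(j\in I).\tag{2}$$

**Lemma 2.2.** *If $N\le N'$, then $B_\lambda$ is torsion-free over $Z_\lambda$, and $\mathrm{End}_{H_\lambda\otimes\mathbf H'}(B_\lambda)=Z_\lambda$.*

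*Proof.* Let $\mathfrak p$ be an associated prime. For each $j$, it is the annihilator of one of the cells of Lemma 2.1. If $a-1\le j\le b+1$, all frozen entries of that cell equal $j$. So $\mathfrak p=0$ as soon as this interval contains two inequivalent elements.

The only exception is case B with $a=\frac12$ and $N=N'$. There the choices $j=\frac12$ and $j=\frac32$ show that a nonzero $\mathfrak p$ has exactly one frozen entry. Let $T$ be the torsion submodule.

Suppose $N=1$. Then $T$ embeds in the quotients of both (K) and (K′). These have weights $(x,x')=(\frac12,-\frac12)$ and $(-\frac12,\frac12)$, so $T=0$.

For general $N$, iterating (K) gives the submodule $(\mathrm{Ind}')^{N-1}B_{1,1}$, which is now known to be $A$-free. The quotient is killed by $g=\prod_{l<N}(x_l-\frac12)$, so $gT=0$. Applying the $\varphi_s$ shows that, for every permutation $w$, the module $T$ is killed by
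$$w(g)\prod_{l<l'}\big(1-(x_l-x_{l'})^2\big).$$
At a generic point with exactly one frozen coordinate, one of these polynomials is nonzero. So $T_{\mathfrak p}=0$, a contradiction.

Finally, by (b), an endomorphism is multiplication by an element of $K^{\mathfrak S_N}=\mathrm{Frac}\,Z_\lambda$. It preserves a finite faithful module, so it lies in the normal ring $Z_\lambda$. ∎

### 2.4. Uniqueness

**Theorem 2.3.** *Two normalized Kudla systems $B,\widetilde B$ with the same parameter satisfy $B_{N,N'}\cong\widetilde B_{N,N'}$ for all $N,N'$.*

*Proof.* By symmetry, assume $N\le N'$. Fix $\lambda$.

**Step 1: reduction to large $N'$.** Take (K′) for $B_{N,N'+1}$ and reduce modulo $x_1'+b+1$. The quotient term $B_{N,N'}$ is unchanged. The submodule becomes $Z_\lambda$-torsion, because $z$ becomes constant. By Lemma 2.2,
$$B_{N,N'}\cong\big(B_{N,N'+1}/(x'_1+b+1)B_{N,N'+1}\big)\big/\text{torsion}$$
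on $\lambda$-components. So $B_{N,N'+1}$ determines $B_{N,N'}$. We may therefore assume that $b+1$ exceeds the absolute values of all entries of $\lambda$.

**Step 2: a cocycle.** Now $f$ is a unit. By (b), both modules equal $\Pi=\bigoplus_i\Pi_i$ over $A\otimes\mathbf H'$. They define two actions of $H_\lambda$ on $\Pi$. Again by (b), these satisfy $\tilde n_w=c_wn_w$ for a cocycle $c:\mathfrak S_N\to K^\times$.

We claim that for every simple reflection $s$,
$$c_s\in A^\times,\qquad\text{and}\qquad c_s(i)=1\ \text{ if } si=i.\tag{3}$$
Here $c_s(i)$ is the value at the closed point $i$.

Assume (3). Choose $i\in\lambda$ dominant, so that its stabilizer is generated by simple reflections. Then $c_w(i)=1$ on that stabilizer. Put $v=\sum_wc_w\,w(e(i))$. We have $v(i)\neq0$ and $w(v)=c_w^{-1}v$. Hence $v\in A^\times$ and $\tilde n_w=vn_wv^{-1}$. Multiplication by $v$ is the required isomorphism.

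**Step 3: proof of (3).** Write $\beta=\beta_s$ and $\kappa=\kappa_s$. We work on the components $i$ and $si$.

*Suppose $\beta(i)\neq\pm\kappa$.* Then $\varphi_s$ is invertible for both actions, so $c_s$ is a unit. If $\beta(i)=0$, both actions of $\varphi_s$ are congruent to $\kappa\ne0$ modulo $\beta$. Hence $c_s(i)=1$.

*Suppose $\beta(i)=\pm\kappa\neq0$.* The two maps $\varphi_s:\Pi_i\rightleftarrows\Pi_{si}$ compose to a prime element $\varpi$ times a unit. So $c_s$ is a unit times a power of $\varpi$. If one of the two maps is divisible by $\varpi$, the other is bijective. Therefore, if $c_s$ is not a unit, then $\varphi_s$ is bijective in one direction and $\tilde\varphi_s$ is bijective in the opposite direction. We exclude this.

First let $s=s_N$. Iterating (K′) gives a surjection $B_{1,N'-N+1}\to B_{1,0}$, and $B_{1,0}$ has weight $a-1$. So $\varphi_s$ is not surjective from weight $1-a$ to weight $a-1$. This persists after applying $(\mathrm{Ind}')^{N-1}$, and it holds for both systems.

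Next let $s$ be a transposition. Right multiplication by the corresponding element $\varphi'\in\mathbf H'$ defines maps $\rho:\Pi_i\rightleftarrows\Pi_{si}$ which are $\mathbf H'$-linear and $s$-semilinear. They satisfy $\rho^2=1-\beta^2$. In the basis of coset representatives, $\rho(1)$ has a coefficient $\pm1$. So neither map is divisible by $\varpi$, and hence neither is bijective. By (b) and the same coefficient, every $\mathbf H'$-linear, $s$-semilinear map is an $A$-multiple of $\rho$. No such map is bijective.

*Suppose $\beta(i)=\kappa=0$.* Then $s=s_N$, $a=1$ and $k'=1$. Since $n_s=s$, the element $c_s$ is a unit. Our identifications were obtained by applying $(\mathrm{Ind}')^{N-1}$ to those for $N=1$, so we may take $N=1$.

In $\Pi_0/x\Pi_0$, the generalized $x'$-weight space of weight $(-b,\dots,-1,0)$ has dimension two. The last variable $x'$ is nonzero on it, since $s'x'+x's'=2$. So there is only one eigenfunctional of this weight, up to scalar. For each system, the surjection onto $B_{1,0}$ is such a functional. It is $s$-invariant for both actions by the normalization. Hence $c_s(0)=1$. ∎

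## 3. The Weil representation is a Kudla system

We use the following description of blocks. It combines the Hecke algebra equivalences of Heiermann and Heiermann–Wu [He, HW] with Lusztig's reduction theorems [L2].

> The block completed at $(\tau,\lambda,\sigma)$ is the module category of $H^\circ\hat\otimes H_\lambda$. The algebra $H^\circ$ is that of the support $(\tau,\emptyset,\sigma)$, and the parameter $k$ depends only on $\sigma$. Normalized Jacquet functors correspond to restriction to parabolic subalgebras. The element $x_l$ records the exponent of the $l$-th distinguished factor.

**Supports with $\tau=\emptyset$.** Let $G_N$ and $G'_{N'}$ run through the towers above $G_0$ and $G'_0$, with Weil representations $\omega_{N,N'}$. Kudla's filtration for the parabolic with Levi factor $\mathrm{GL}_1\times G_{N-1}$ reads
$$0\to i_{P'}^{G'}\big(C_c^\infty(\mathrm{GL}_1)\otimes\omega_{N-1,N'-1}\big)\to r_P\,\omega_{N,N'}\to\chi_{b+1}\otimes\omega_{N-1,N'}\to0 .\tag{4}$$
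Here $\chi_c$ is the distinguished character of exponent $c$, and the regular representation $C_c^\infty(\mathrm{GL}_1)$ is twisted by $\xi\boxtimes\xi'$ in case B.

For case B, see [Ku] and [GT, Lemma 5.1]; the exponent is $(\alpha+1)/2=b+1$. For case A, see [Mi, Proposition 3.2]; after our twist the exponent is $m-n+\frac12=b+1$. There is a symmetric sequence for $G'$, with exponent $-b$.

Project to the Bernstein blocks of $\sigma$ and $\sigma'$. By induction, (4) shows that the resulting modules are finitely generated, so completion is exact on them. Let $B_{N,N'}$ be the sum of their completions at all $(\lambda,\lambda')$. We have $B_{0,0}=\mathbb C$ by Kudla's theorem on cuspidal lifts [Ku; MVW, Ch. 3].

On $C_c^\infty(\mathrm{GL}_1)$ the two exponents are $z$ and $-z$. By second adjointness, $i_{P'}^{G'}$ is left adjoint to the Jacquet functor of the opposite parabolic. Conjugating that parabolic to a standard one inverts the $\mathrm{GL}_1$-exponent in case B, and moves it to the last position in case A. So the first term of (4) becomes $\mathrm{Ind}'B_{N-1,N'-1}$. Thus $B$ is a Kudla system.

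**General supports.** Let $\mathfrak B$ be the completion of $\omega$ at matched supports. Let $B$ be the $(\lambda,\lambda')$-component of the system above. Assume $N\le N'$, and put $Z=Z_\lambda$.

For a cuspidal factor of $\tau$, only the bottom term of Kudla's filtration contributes, because every other term involves a distinguished character. Removing these factors one at a time gives
$$\mathfrak B\cong H'^\circ\hat\otimes B\qquad\text{over } H_\lambda\otimes H'^\circ\otimes H'_{\lambda'} .$$
Symmetrically, $\mathfrak B\cong H^\circ\hat\otimes B$.

Suppose $B\ne0$, and put $Q=\mathrm{Hom}_{H_\lambda\otimes H'_{\lambda'}}(B,\mathfrak B)$. By Lemma 2.2, $\mathfrak B=Q\otimes_ZB$, and $Q$ is free of rank one over both $H^\circ\hat\otimes Z$ and $H'^\circ\hat\otimes Z$. These algebras are therefore opposite to each other, with $Q$ as regular bimodule.

Reducing modulo the maximal ideal of $Z$ gives $H'^\circ\cong(H^\circ)^{\rm op}$. The remaining discrepancy is a $Z$-linear automorphism of $H^\circ\hat\otimes Z$. It extends to $H^\circ\hat\otimes H_\lambda$, and we absorb it into the equivalence. Then
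$$\mathfrak B\cong H^\circ\hat\boxtimes B.\tag{5}$$

## 4. The slice is a Kudla system

We use mixed Hodge modules on quotient stacks [Sa, Tu]. A graded mixed Hodge structure is called *pure* if its degree $n$ part has weight $n$.

### 4.1. Lusztig's sheaves

Let $\mathfrak X_V^c$ classify pairs $(x,\ell)$, where $\ell\subset V_c$ is a line killed by $x$, isotropic in case B. Put $V_\ell=V/\ell$ in case A and $V_\ell=\ell^\perp/\ell$ in case B. Let $F_c$ be pull-back followed by push-forward along
$$\mathfrak X_{V_\ell}\leftarrow\mathfrak X_V^c\to\mathfrak X_V .$$

In case B, the stabilizer of the open orbit of $\mathfrak X_{V^0}$ has one factor $\{\pm1\}$ for each string. The cuspidal local system has sign $(-1)^{\lceil l/2\rceil}$ on the factor for the string of length $l$. Let $\mathcal C$ be its extension by zero. In case A, take $V^0=0$ and $\mathcal C=\mathbb C$. Put
$$L_\lambda=\bigoplus_{i\in\lambda}F_{i_1}\cdots F_{i_N}\mathcal C .$$
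Define $L'_{\lambda'}$ likewise. In case A it is defined on $\mathfrak X_{W^*}$, which we identify with $\mathfrak X_W$ by transposition.

We use the following standard results [L1, L3, LY]. For full orthogonal groups see [AMS] and [So, Theorems A and B].

* **(G1)** The sheaf $\mathcal C$ is clean. Hence $L_\lambda$ is semisimple and pure of weight $0$.
* **(G2)** We have $\mathrm{Ext}^*(L_\lambda,L_\lambda)^\wedge\cong H_\lambda$. The $e(i)$ are the projectors onto the summands, and $x_l-i_l$ is a fixed multiple of the Chern class of the $l$-th line. Induction gives the parabolic embeddings of Hecke algebras.
* **(G3)** The restriction of $L_\lambda$ to $B\mathbb G_m\times\mathfrak X_{V_\ell}$, in the sense adjoint to induction, is a sum of shifted summands of $\mathbb C\boxtimes L_{\lambda-c}$. It is zero if $c$ cannot be removed from $\lambda$. Simple perverse sheaves that do not occur in $L_\lambda$ have no extensions with those that do.
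* **(G4)** The algebra $\mathrm{Ext}^*(L_\lambda,L_\lambda)$ is pure.

We comment on two points. For the last assertion of (G2), Lusztig's isomorphism on the whole Lie algebra is defined by the Weyl group action and by Chern classes, so it respects induction. The localized isomorphism comes from restriction to torus fixed points, which is natural in the sheaf being induced. Statement (G4) follows by stratifying by orbits, because contracting actions on transversal slices make the intersection complexes pointwise pure.

### 4.2. The geometric Kudla sequence

When $J\neq0$, the slice has an intrinsic description.

* In case A, it classifies $(\hat x,w,w^*)$ with $w\in\widehat U_t$, $w^*\in\widehat U_u^*$ and $w^*(\hat x^{t-u}w)=1$.
* In case B, it classifies $(\hat x,w)$ with $w\in\widehat U_t$ and $\langle w,\hat x^{2t}w\rangle=-1$. Put $w^*=-\langle w,\cdot\rangle$.

Indeed, let $J$ be spanned by the $\hat x^lw$, and let $U$ be the common kernel of the $w^*\hat x^l$, for $0\le l\le t-u$. Then $\hat x$ has the form (1). Rescaling $w$ shows that the normalizing constant is irrelevant.

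Write $\mathcal Y(V,W)$ for the correspondence of §1.2.

**Lemma 4.1.** *The stack $\mathcal Y(V,W)\times_{\mathfrak X_V}\mathfrak X_V^c$ has a closed substack $\mathcal Z$, with open complement $\mathcal U$, such that:*

1. *$\mathcal Z$ is an affine bundle of rank at most one over $\mathcal Y(V_\ell,W_\ell)\times_{\mathfrak X_{W_\ell}}\mathfrak X^c_W$. This map respects the line $\ell$ and the maps to $\mathfrak X_{V_\ell}$ and $\mathfrak X_W$.*
2. *$\mathcal U$ is empty unless $c=b+1$. In that case $\mathcal U\cong\mathcal Y(V_\ell,W)$ over $\mathfrak X_{V_\ell}\times\mathfrak X_W$, and $\ell$ is trivial on $\mathcal U$.*

*Proof.* **First suppose $b\ge-\frac12$,** so that $V=U$ and $t=b$.

Define $\mathcal Z$ by $\eta(\ell)=0$. There $\hat x\ell=0$, and all the data descend to $U_\ell$ and to $\widehat U_\ell=U_\ell\oplus J$. Conversely, suppose $(\hat x,\ell)$ and the descended data are given. A point of $\mathcal Z$ is then a lift of the vector $w_t$, taken in $\ell^\perp$ in case B. This includes $J=0$, where $w_t=y$. The lifts form a torsor under $\ell$ if $c=t$, and the lift is unique otherwise.

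On $\mathcal U$ we have $c=t+1$. The line $\ell$ has a unique generator $w_{t+1}$ with $\eta(w_{t+1})=1$, and $\hat xw_{t+1}=w_t$. So the string extends by $w_{t+1}$, and in case B also by $w_{u-1}=y$. This gives a point of the slice for the longer string. If $J=0$ in case A, take $w^*=\eta$. The new complement is canonically $U_\ell$, with the operator induced by $x$.

Conversely, given a point of the longer slice, put $w_t=\hat xw_{t+1}$ and $\ell=\mathbb Cw_{t+1}$. These constructions are mutually inverse.

**Now suppose $b<-\frac12$,** so that $V=\widehat U$, $J\ne0$ and $u=b+1$.

Define $\mathcal Z$ by $\ell\subset U$. There $x\ell=0$ and $\eta(\ell)=0$, so the data descend. The fibres of the resulting map consist of the lifts of $y$.

On $\mathcal U$, the line has a unique generator $w_c-v$, with $u\le c\le t$ and $v\in U_c$. The condition $w_{c-1}=xv$ forces $c=u$ and $y=xv$. Thus $v\in U_u$ replaces $y$ as a coordinate. There are three cases.

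* In case A, we have $w_u=v$ in $\widehat U/\ell$. So we obtain (1) for the string $[u+1,t]$, with $v$ in place of $y$.
* In case B with $t>0$, the line is automatically isotropic. Embed $U$ in $\ell^\perp/\ell$ by $v'\mapsto v'-\langle v',v\rangle w_t$. This is an isometry onto the orthogonal complement of $w_{1-t},\dots,w_{t-1}$. Again $w_{-t}=v$ modulo $\ell$. After rescaling the string, the induced operator is (1) for $[1-t,t-1]$.
* In case B with $t=0$, isotropy means $\langle v,v\rangle=1$. Then $\ell^\perp/\ell\cong v^\perp\subset U$, with the projection of $x$ as operator. The pairs $(x,v)$ form the slice with large space $U$ and string $\mathbb Cv$.

In each case the result is $\mathcal Y(V_\ell,W)$. ∎

**Proposition 4.2.** *The groups*
$$B^{\rm geo}_{\lambda,\lambda'}=H^*\big(\mathcal Y,\mathbb D(p^*L_\lambda\otimes q^*L'_{\lambda'})\big)$$
*are pure, and their completions form a Kudla system with parameter $a$.*

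*Proof.* The two Ext algebras act by functoriality. By adjunction,
$$B^{\rm geo}_{\lambda,\lambda'}=\mathrm{Ext}^*(q_!p^*L_\lambda,\mathbb DL'_{\lambda'})=\mathrm{Ext}^*(L_\lambda,\mathbb D\,p_!q^*L'_{\lambda'}).\tag{6}$$

Suppose $N=N'=0$. Either $V=W=0$, or $J$ is the longest string of the larger space. In the latter case $y=0$, and $x$ lies in the open orbit exactly when $x\oplus J$ does. The two cuspidal characters are compatible, so $B^{\rm geo}=\mathbb C$.

Now induct on $N+N'$, and suppose $N\ge1$. We have $L_\lambda=\bigoplus_cF_cL_{\lambda-c}$. By base change, the $c$-summand of $B^{\rm geo}$ is the cohomology of $\mathbb D(L_{\lambda-c}\otimes L'_{\lambda'})$ on the stack of Lemma 4.1. Consider the long exact sequence for $\mathcal Z$ and $\mathcal U$.

The open part contributes $B^{\rm geo}_{\lambda-c,\lambda'}$ if $c=b+1$, and zero otherwise. Since $\ell$ is trivial there, $x_1$ acts on it by $b+1$.

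By the Thom isomorphism and base change, the closed part contributes
$$\mathrm{Ext}^*(F_c\mathcal G,\mathbb DL'_{\lambda'}),\qquad\text{where }\mathcal G=q_!p^*L_{\lambda-c}\text{ on }\mathfrak X_{W_\ell}.$$
Let $L''$ be the Lusztig sheaf on $\mathfrak X_{W_\ell}$. After completion, composition and (G2) define a map from the $c$-component of $\mathrm{Ind}'\,\mathrm{Ext}^*(\mathcal G,\mathbb DL'')$ to this group.

This map is an isomorphism. Indeed, by adjunction the target is the Ext group from $\mathbb C\boxtimes\mathcal G$ to the restriction of $\mathbb DL'_{\lambda'}$. By (G3), that restriction is a sum of shifted summands of $\mathbb C\boxtimes\mathbb DL''$, and for each such summand the assertion is tautological.

The line $\ell$ is the same on both sides, so $x_1=z$. In case A, its dual is the last quotient of a flag in $W^*$, which agrees with the convention $z=-x'_{N'}$.

Both contributions are pure, by induction and (G4). The connecting maps raise degree and preserve weight, so they vanish. This proves purity and (K).

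The construction is symmetric in the two sides, after dualizing in case A. So (K′) follows as well. ∎

Theorem 2.3, Proposition 4.2 and (5) prove **Theorem A**.

## 5. Proof of Theorem B

For a complex $\mathcal F$ on $\mathfrak X_V$, put $M(\mathcal F)=\mathrm{Ext}^*(L_\lambda,\mathcal F)$. For an intersection complex $\mathcal I$ occurring in $L_\lambda$, let $S_{\mathcal I}$ be the simple quotient of the projective module $M(\mathcal I)$. Put
$$t_r(\mathcal F)=\sum_j[\mathrm{gr}^W_{j+r}\,{}^p\mathcal H^j\mathcal F:\mathcal I].$$
The next lemma is a version of the usual weight complex argument.

**Lemma 5.1.** *If $M(\mathcal F)$ is pure, then $t_r(\mathcal F)=\dim\mathrm{Tor}_r(S_{\mathcal I}^*,M(\mathcal F))$ for all $r\in\mathbb Z$.*

*Proof.* Polarizable pure Hodge structures are semisimple. So we can choose Hodge substructures $E_{\mathcal I}\subset\mathrm{Ext}^*(\mathcal I,\mathcal F)$ that generate $M(\mathcal F)$ minimally. Complexes of mixed Hodge structures split, so these inclusions lift to a morphism
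$$\mathcal P=\bigoplus_{\mathcal I} E_{\mathcal I}\otimes\mathcal I\to\mathcal F .$$
Here $\mathcal P$ is pure of weight $0$, and $M(\mathcal P)\to M(\mathcal F)$ is a projective cover.

We prove the lemma, together with the injectivity of ${}^p\mathcal H^*\mathcal P\to{}^p\mathcal H^*\mathcal F$, by induction on the length of a minimal resolution of $M(\mathcal F)$. If $M(\mathcal F)=0$, both follow from (G3).

Otherwise let $\mathcal F_1$ be the fibre of $\mathcal P\to\mathcal F$. Then $M(\mathcal F_1)$ is the first syzygy, and it is pure. Let $\mathcal P_1\to\mathcal F_1$ be its cover. By minimality, the composite $\mathcal P_1\to\mathcal P$ lies in the radical, so it vanishes on perverse cohomology.

By induction, ${}^p\mathcal H^j\mathcal F_1/{}^p\mathcal H^j\mathcal P_1$ has no constituent of weight $j$ that occurs in $L_\lambda$. Every constituent of ${}^p\mathcal H^j\mathcal P$ is of that kind. Hence ${}^p\mathcal H^j\mathcal F_1\to{}^p\mathcal H^j\mathcal P$ is zero, and we obtain exact sequences
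$$0\to{}^p\mathcal H^j\mathcal P\to{}^p\mathcal H^j\mathcal F\to{}^p\mathcal H^{j+1}\mathcal F_1\to0 .$$
So $t_0(\mathcal F)=\dim E_{\mathcal I}$, and $t_r(\mathcal F)=t_{r-1}(\mathcal F_1)$ for $r\neq0$. The dimensions of the Tor groups obey the same recursion. ∎

Let $\varepsilon'$ be a primitive idempotent of $H'_{\lambda'}$ for $\pi'$. Completion does not change Tor against a simple module. So by (5),
$$[\Theta_r(\pi):\pi']=\dim\mathrm{Tor}^{H_\lambda}_r(S^*_{\mathcal I_\pi},\varepsilon'B).$$
By Theorem A and (6), $\varepsilon'B$ is the completion of $M(\mathbb D\,p_!q^*\mathcal I_{\pi'})$. This module is pure by Proposition 4.2. Apply Lemma 5.1 and dualize. Our intersection complexes are self-dual up to shift, since their local systems have order at most two. This proves **Theorem B**. ∎

**Example.** Take $(\mathrm{GL}_2,\mathrm{GL}_2)$ with $\lambda=\lambda'=\{\pm\frac12\}$. Then $x$ is a scalar and $\hat x=x+y\eta$. The constant sheaf corresponds to the trivial representation, and the skyscraper $\delta_0$ to the Steinberg representation.

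The generic stalk of $p_!q^*\delta_0$ is $H^*_c(\mathbb G_m)$. It has weight $2$ in degree $2$ and weight $0$ in degree $1$. So $\mathrm{St}$ occurs once in $\Theta_0(\mathbf 1)$ and once in $\Theta_1(\mathbf 1)$. This agrees with the computation recalled in [CLLTZ].

## 6. Proof of Theorem C

A cocharacter of the automorphism group scales the arrows being reversed. So our sheaves are conic in those arrows, and the Fourier–Sato transform applies [KS, §3.7]. In this section we ignore shifts when identifying functors.

The stacks $\mathfrak X^\sharp$ have finitely many orbits, and each orbit is determined by its underlying quiver representation. This is Gabriel's theorem in case A and [DW] in case B. By Krull–Schmidt, $\iota$ is injective on orbits.

The reductive quotient of a stabilizer is a product of general linear, symplectic and orthogonal groups of multiplicity spaces. If $J\neq0$ has multiplicity $e$, its factor is $\mathrm{GL}_e$ in case A and $\mathrm O_e$ in case B.

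**The functors when $J\ne0$.** The functor from $\mathfrak X_{\widehat U}$ to $\mathfrak X_U$ has two steps. First it restricts the arrows that are not being reversed along $x\mapsto x\oplus J$. Then it pushes forward along the linear projection that forgets $(y,\eta)$.

The Fourier transform turns this push-forward into restriction along the dual inclusion. So the functor becomes $\iota^*$. By duality and adjunction, the functor in the other direction becomes $\iota_!$.

**The functors when $J=0$.** Both functors are additive convolution with the direct image of the constant sheaf under $(y,\eta)\mapsto\pm y\otimes\eta$. They become tensor product with its Fourier transform $\mathcal K$.

A point $\zeta$ of the reversed arrow defines a quadratic form $Q=\eta(\zeta y)$ on the space $Y$ of pairs $(y,\eta)$. Then $\mathcal K_\zeta=H^*_c(\{\mathrm{Re}\,Q\le0\})$. The set $\{\mathrm{Re}\,Q>0\}$ is the product of $\{Q=1\}$ with a half-plane. So $\mathcal K$ is the cone of the family of Gysin maps
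$$H_c^*(\{Q=1\})(-1)[-2]\to H_c^*(Y).$$
This gives $\mathcal K$ a Hodge structure. By the cohomology of affine quadrics, $\mathcal K_\zeta$ is one-dimensional. It is pure of weight $0$ if the rank of $Q$ is even, and of weight $1$ if the rank is odd. The central element $-1$ acts on it by $(-1)^{\mathrm{rk}\,Q}$. Hence $\mathcal K$ is a sum of two pointwise pure complexes.

**Necessity.** By symmetry, let $\pi$ be on the side of $U$. Suppose $\pi\boxtimes\pi'$ is a quotient of $\omega$. Then each of $\pi,\pi'$ occurs in the big lift of the other.

Let $J\neq0$. By Theorem B, $\mathrm{IC}(O,\mathcal L)$ occurs in the perverse cohomology of $\iota^*\mathrm{IC}(\widehat O,\widehat{\mathcal L})$. Likewise $\mathrm{IC}(\widehat O,\widehat{\mathcal L})$ occurs in that of $\iota_!\mathrm{IC}(O,\mathcal L)$. So each of $\iota(O)$ and $\widehat O$ lies in the closure of the other, and they are equal.

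Now $O=\iota^{-1}(\widehat O)$ is open in the support of $\iota^*\mathrm{IC}(\widehat O,\widehat{\mathcal L})$. Restricting to $O$ gives $\mathcal L=\iota^*\widehat{\mathcal L}$, and
$$\sum_r[\Theta_r(\pi):\pi']=1 .\tag{7}$$
For $J=0$, the same argument gives the condition in part 2, and it gives (7) in both directions.

**Multiplicity one.** It remains to compute $[\Theta(\pi'):\pi]$ when $J\neq0$. Over $\widehat O$, the complex $\iota_!\mathrm{IC}(O,\mathcal L)$ is $\widehat{\mathcal L}\otimes\iota_!\mathbb C$. The fibre of $\iota$ is the smooth variety $\mathrm{Aut}(x\oplus J)/\mathrm{Aut}(x)$.

In case B, the fibre has the homotopy type of $\mathrm O_e/\mathrm O_{e-1}$. Its cohomology consists of the trivial character and the determinant, once each. So $\widehat{\mathcal L}$ occurs once.

In case A, the fibre has the homotopy type of $\mathrm{GL}_e/\mathrm{GL}_{e-1}$, so $\sum_r[\Theta_r(\pi'):\pi]=2$. The alternating sum is zero. Indeed, it is unchanged when $\pi'$ is deformed by a formal unramified twist, and the generic twist has no lifts by §2.2(b), since $N'>N$. One copy of $\pi$ lies in degree $0$, so the other lies in odd degree. This proves part 3.

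**Sufficiency.** Assume the condition in part 1 or 2. Let $\mathcal F$ be the Verdier dual of $\iota^*\mathrm{IC}(\widehat O,\widehat{\mathcal L})$ if $J\neq0$. If $J=0$, let it be the dual of the tensor product of $\mathrm{IC}(\widehat O,\widehat{\mathcal L})$ with the relevant summand of $\mathcal K$.

We use the Hodge structures defined directly on $\mathfrak X^\sharp$. After a shift, $\mathcal F$ has weights $\ge0$, and it is pure of weight $0$ on $O$, which is open in its support. So $\mathrm{IC}(O,\mathcal L)$ embeds in $W_j\,{}^p\mathcal H^j\mathcal F$ for some $j$.

This embedding lifts to a morphism $\mathrm{IC}(O,\mathcal L)[-j]\to\mathcal F$. Indeed, the obstruction maps an object of weight $0$ to $({}^p\tau_{<j}\mathcal F)[1]$, which has weights $\ge1$, so it vanishes.

Under the Fourier equivalence, this morphism is an element of $\varepsilon'B$. It is nonzero on perverse cohomology, so it lies outside the radical. Hence $\pi'$ occurs in $\Theta(\pi)$.

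So $\Theta(\pi)$ has an irreducible quotient $\pi''$ with the cuspidal support of $\pi'$. By necessity, $\pi''$ satisfies the same conditions as $\pi'$. These conditions determine it, except in case B with $e=1$, where $\mathcal L$ has two extensions. The two extensions differ on the central element $-1$, which acts by a single scalar on the Lusztig sheaf. Hence $\pi''=\pi'$. ∎

## 7. Proof of Theorem D

The first assertion follows from (2) and (5).

Now consider case A, and put $\delta=m-n=N'-N$. As a $G$-module, $\omega$ is a direct sum of finitely generated modules. So its projective dimension is the largest $r$ for which some $\Theta_r(\pi)$ is nonzero.

**Upper bound.** Suppose $\Theta_r(\pi)\neq0$. We may assume $r+\delta+1>0$, since otherwise the bound is trivial. By (2),
$$n\ge N=\sum_jm_j(\lambda)\ge\sum_j\big(r-d(j)\big)_+=r(r+\delta+1).$$
For the last equality, note that $d$ takes its minimum $0$ at $\delta+2$ points if $\delta\ge0$. If $\delta<0$, it takes its minimum $-\delta-1$ at $-\delta$ points. On either side it increases with slope one.

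**Lower bound.** Let $r$ be the stated maximum, and assume $r\ge1$. Then $s=r+\delta+1\ge1$; when $\delta<0$ this holds because $-\delta$ satisfies the defining inequality. By (5), we may add $n-rs$ undistinguished characters to a support. So we may assume $N=n=rs$.

Take a rectangle with $r$ rows and $s$ columns. Write $a-1+l'-l$ in the box in row $l$ and column $l'$. Let $S$ be the corresponding Speh module. It has a weight basis indexed by standard tableaux, and each weight lists the entries in the order of the tableau. Every weight ends in $a-1+s-r=b+1$, and every entry is at least $a-r$.

Let $N'\le m$, and let $b_1=a-1+N'-n\le b$. In (K′), take the summand where $x_1'$ is near $-b_1$. Its submodule is induced from a module on which $x_n$ is near $b_1$. No weight of $S$ ends in $b_1$, so this submodule has no Ext groups with $S$. Therefore $\mathrm{Ext}^r(B_{n,N'-1},S)$ is a summand of $\mathrm{Ext}^r(B_{n,N'},S)$. Since $n-r\le m$, it suffices to treat $N'=n-r$.

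For this $N'$, the number $b_1=a-1-r$ is not an entry of $\lambda$. By §2.2(b), all the quotients obtained by iterating (K′) then vanish at $\lambda$. So $B_\lambda$ is the $\lambda$-component of $\mathrm{Ind}^{n-r}B_{r,0}$, and
$$\mathrm{Ext}^r_{\mathbf H_n}(B_\lambda,S)=\mathrm{Ext}^r_{\mathbf H_r}(B_{r,0},S).$$

The module $B_{r,0}$ has weight $(a-r,\dots,a-1)$. The only initial shape with these entries is the first column. So the corresponding summand of $S|_{\mathbf H_r}$ is a nonzero sum of copies of the character of weight $(a-1,\dots,a-r)$.

These two characters correspond to the trivial and Steinberg representations of $\mathrm{GL}_r(D)$, with the same twist. Their $\mathrm{Ext}^r$ is nonzero. To see this, use the Koszul resolution, which gives the complex $\mathrm{Hom}_{\mathfrak S_r}(\Lambda^\bullet\mathbb C^r,\mathrm{sgn})$. This is one-dimensional in degrees $r-1$ and $r$, and zero elsewhere. Its differential is a multiple of the difference of the two values of $\sum x_l$, which is zero. ∎

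## References

* [AG] H. Atobe, W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. 210 (2017).
* [AMS] A.-M. Aubert, A. Moussaoui, M. Solleveld, *Graded Hecke algebras for disconnected reductive groups*, arXiv:1607.02713.
* [APS] J. Adams, D. Prasad, G. Savin, *Euler–Poincaré characteristic for the oscillator representation*, Progr. Math. 323 (2017).
* [BH] P. Bakić, M. Hanzer, *Theta correspondence for p-adic dual pairs of type I*, J. reine angew. Math. 774 (2021).
* [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
* [CLLTZ] R. Chen, Y. Li, X. Long, C. Tang, J. Zou, *Godement–Jacquet L-function and homological theta lifting*, arXiv:2507.07531.
* [CZ] R. Chen, J. Zou, *Big theta equals small theta generically*, arXiv preprint (2023).
* [Dr] J. Droschl, *Higher theta lifts via BGG resolutions*, arXiv:2611.07090.
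* [DW] H. Derksen, J. Weyman, *Generalized quivers associated to reductive groups*, Colloq. Math. 94 (2002).
* [FH] B. Farang-Hariri, *Geometric tamely ramified local theta correspondence in the framework of the geometric Langlands program*, arXiv preprint.
* [FSX] Y. Fang, B. Sun, H. Xue, *Godement–Jacquet L-functions and full theta lifts*, arXiv:1709.05759.
* [Fu] H. Fu, *Derived Weil representation and relative Langlands duality*, arXiv:2603.26058.
* [GaW] W. T. Gan, B. Wang, *Generalised Whittaker models as instances of relative Langlands duality*, arXiv preprint (2023).
* [GT] W. T. Gan, S. Takeda, *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. 29 (2016).
* [GW] Z. Geng, K. Wu, *Multiplicity one property for Archimedean theta correspondence*, arXiv:2609.26630.
* [He] V. Heiermann, *Opérateurs d'entrelacement et algèbres de Hecke avec paramètres d'un groupe réductif p-adique : le cas des groupes classiques*, Selecta Math. 17 (2011); *Local Langlands correspondence for classical groups and affine Hecke algebras*, Math. Z. 287 (2017).
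* [HW] V. Heiermann, C. Wu, *Intertwining algebras and affine Hecke algebras for finite central extensions of classical p-adic groups with application to metaplectic groups*, arXiv:2508.04303.
* [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
* [Ku] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).
* [L1] G. Lusztig, *Cuspidal local systems and graded Hecke algebras* I, Publ. Math. IHÉS 67 (1988); II, CMS Conf. Proc. 16 (1995).
* [L2] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).
* [L3] G. Lusztig, *Study of perverse sheaves arising from graded Lie algebras*, Adv. Math. 112 (1995).
* [LY] G. Lusztig, Z. Yun, *Z/m-graded Lie algebras and perverse sheaves, I*, Represent. Theory 21 (2017).
* [MC] *On the Muić conjecture II – the structure of the big theta lift*, arXiv:2612.09534.
* [Me] D. Mezer, *Towards the relative Langlands duality for orthosymplectic pairs*, arXiv:2606.03187.
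* [Mi] A. Mínguez, *Correspondance de Howe explicite : paires duales de type II*, Ann. Sci. Éc. Norm. Supér. 41 (2008).
* [MQYZ] J.-J. Ma, C. Qiu, Z. Yun, J. Zou, *Theta correspondence and Springer correspondence*, arXiv:2512.13020.
* [Mu] G. Muić, *On the structure of theta lifts of discrete series for dual pairs (Sp(n), O(V))*, Israel J. Math. 164 (2008).
* [MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.
* [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
* [So] M. Solleveld, *Graded Hecke algebras, constructible sheaves and the p-adic Kazhdan–Lusztig conjecture*, arXiv:2106.03196.
* [Tu] S. Tubach, *Mixed Hodge modules on stacks*, arXiv preprint (2024).
* [Wu] K. Wu, *On irreducibility and multiplicity one property for non-Archimedean type-II theta lifting*, arXiv:2609.39683.
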